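# Gaudin–Calogero operators, multiplicity one and commuting schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We study the eigenvalue problem for the quantum Hitchin system of a punctured elliptic curve, for any simple Lie algebra and any finite-dimensional irreducible modules at the punctures. The joint eigenvalues are opers. We show that each of them has exactly one Weyl-invariant eigenfunction, up to a scalar. The number of independent regular eigenfunctions is the Cohen–Macaulay type of the commuting scheme of the dual group at the monodromy of the oper. For $sl_2$, the eigenspace has dimension 3 if this monodromy is scalar, and 2 otherwise. The proof also shows that the commuting scheme of a complex reductive Lie algebra is Cohen–Macaulay and reduced.*

## Introduction.

In [5], B. Enriquez and V. Rubtsov wrote down the Hitchin system of a punctured elliptic curve and quantized it for $GL_2$ (Prop. 5.1 there). They suggested that the resulting Gaudin–Calogero operators come from the center at the critical level, as in the construction of A. Beilinson and V. Drinfeld [1]. They also posed the eigenvalue problem for these operators, on functions with values in the zero weight space of a tensor product.

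In genus zero the corresponding problem is solved: the eigenvalues are the opers without monodromy, and every eigenspace is a line ([19], [8], [23]). In genus one, operators were obtained from the center by P. Etingof [6] and by G. Kuroki and T. Takebe [17]. An explicit commuting family for $gl_n$ was given by V. Rubtsov, A. Silantyev and D. Talalaev [22]. Bethe eigenfunctions were found by G. Felder and A. Varchenko [9], and were related to second order operators, for $sl_2$, by D. Thompson and A. Varchenko [24]. These works do not determine the multiplicity of an arbitrary eigenvalue.

In this paper we treat all eigenvalues, with no genericity assumption on the curve, the punctures or the weights. The Weyl group $W$ acts on each eigenspace, and one might expect to obtain the regular representation every time. This fails for every simple Lie algebra (Cor. 5.3). Our main result, Thm. 5.2, gives the correct statement. The trivial representation of $W$ always occurs exactly once. The sign representation corresponds to the eigenfunctions that are regular on the moduli stack near the trivial bundle. Its multiplicity depends only on the monodromy $(A,B)$ of the oper: it is the Cohen–Macaulay type of the scheme $AB=BA$ at that point. For $sl_2$, the case considered in [5], this determines every eigenspace. In higher rank we determine the other isotypic components only at smooth points of the spectrum.

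We first show that the spectrum is Cohen–Macaulay, using theorems of B. Feigin, E. Frenkel and L. Rybnikov [8] and of B. Kostant [16]. We then cut it out of the product of the commuting scheme and an affine space by the expected number of equations. A count of multiplicities transfers the Cohen–Macaulay property to the commuting scheme. In particular, the equation $[x,y]=0$ defines a Cohen–Macaulay and reduced scheme in any complex reductive Lie algebra (Cor. 3.4). For matrices this is the problem of M. Artin and M. Hochster. R. Richardson [21] proved that this scheme is irreducible, V. Ginzburg [13] that its normalization is Cohen–Macaulay, and P. Li, D. Nadler and Z. Yun [18] that its ring of invariants is reduced, also using Langlands duality in genus one. A proof of the full statement by other methods is announced in the preprint [4] of J.-Y. Charbonnel; we do not use it.

## 1. Opers and the center at the critical level.

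*1.1. Notation.* Let $\mathfrak g$ be a complex simple Lie algebra of rank $r$, $G$ its adjoint group, $\mathfrak h$ a Cartan subalgebra, $\Lambda\subset\mathfrak h$ the coweight lattice, and $d_1=2,\dots,d_r$ the degrees of $\mathfrak g$. We identify $\mathfrak g$ with $\mathfrak g^*$ by the invariant form for which long roots have square length 2.

Let $\check G$ be the dual group, which is simply connected. Let $\check{\mathfrak b}=\check{\mathfrak h}\oplus\check{\mathfrak n}$ be a Borel subalgebra of $\check{\mathfrak g}$, and let $f_k$ be root vectors for the negative simple roots $-\check\alpha_k$. Put $p_{-1}=\sum f_k$. Let $p_{-1}+\sum\mathbb Cp_j$ be the Kostant slice, with $p_j$ of principal degree $d_j-1$.

*1.2. Opers on the disc.* An oper on the formal punctured disc has a unique canonical form
$$\partial_t+p_{-1}+\sum_{j=1}^r v_j(t)p_j.\tag{1}$$
Let $\lambda$ be a dominant weight of $\mathfrak g$. The oper has a regular singularity with residue $-\lambda-\rho$ if $v_j(t)=\sum_{n\ge0}v_{j,n}t^{n-d_j}$, where the $v_{j,0}$ are certain constants depending on $\lambda$. By [11, §2.9] (see also [8, §2.3]), such an oper can be brought to the form
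$$\partial_t+\sum_k t^{\langle\lambda,\check\alpha_k\rangle}f_k+\frac\nu t+(\text{an element of }\check{\mathfrak b}[[t]]),\qquad \nu\in\check{\mathfrak n}.\tag{2}$$
This is done by a gauge transformation in $\exp\check{\mathfrak n}((t))$, polynomial in the $v_{j,n}$, followed by $t^{-\lambda}$. After truncation we may take it to be a Laurent polynomial in $t$.

The monodromy is trivial in the adjoint group if and only if $\nu=0$. Let $Z_\lambda$ be the quotient of $\mathbb C[v_{j,n},\,n\geq1]$ by the coordinates of $\nu$. It is graded by $\deg v_{j,n}=n$.

*1.3. Results that we use.* Write $a[n]=a\otimes t^n$. Let $\mathbb V_\lambda$ be the $\hat{\mathfrak g}$-module of level $-h^\vee$ induced from $V_\lambda$. It is graded by depth: $V_\lambda$ has depth 0, and $a[-n]$ raises the depth by $n$.

**(A)** ([7], [12]) There are homogeneous generators $P_j$ of $\mathbb C[\mathfrak g]^G$ and $G$-invariant vectors $S_j=P_j[-1]+(\text{shorter monomials})$ of depth $d_j$ in $\mathbb V_0$, whose fields $S_j(t)$ commute with $\hat{\mathfrak g}$. The assignment $v_j(t)\mapsto S_j(t)$ defines a graded action of $Z_\lambda$ on $\mathbb V_\lambda$.

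For $\mu\in\mathfrak g$, the quotient of $\mathbb V_\lambda$ by the images of all $a[-n]-\delta_{n1}(\mu,a)$, $n\geq1$, is identified with $V_\lambda$. An element $b\in Z_\lambda$ of degree $d$ acts on it by an operator $b(\mu)$, which is an equivariant homogeneous polynomial of degree $d$ in $\mu$. These operators give the action of the shift of argument algebra. As functions of $\mu$ they form T. Hausel's big algebra [14].

If we apply the field of $a_1[-n_1]\cdots a_l[-n_l]|0\rangle$ to $V_\lambda$ and project, we get the product, in reverse order, of the operators $\partial_t^{n_s-1}\big((\mu,a_s)+a_s/t\big)/(n_s-1)!$. Each shorter monomial of $S_j$ has a factor with $n_s\ge2$, so it contributes $O(t^{-2})$. Hence
$$v_{j,n}(\mu)=0\quad(n>d_j),\qquad v_{j,d_j}(\mu)=P_j(\mu),\qquad v_{j,d_j-1}(\mu)=dP_j(\mu)\in\mathfrak g.\tag{3}$$

**(B)** ([8], Thms. A, B and 1) For generic $\mu$, the $b(\mu)$ are simultaneously diagonalizable on $V_\lambda$, with simple joint spectrum. For a regular nilpotent $\mu=e$, $V_\lambda$ is free of rank one over $Z_\lambda/(v_{j,n},\,n\ge d_j)$. This ring is a complete intersection, so $V_\lambda^*$ is also free of rank one over it.

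**(C)** ([16]) The $dP_j(e)$ span the centralizer $\mathfrak g^e$. For a finite-dimensional $G$-module $V$, the module $(\mathbb C[\mathfrak g]\otimes V)^G$ is free of rank $\dim V[0]$ over $\mathbb C[\mathfrak g]^G$. Evaluation at $e$ identifies its quotient by the $P_j$ with $V^{\mathfrak g^e}$.

*1.4. Opers on the elliptic curve.* Let $L=\mathbb Z+\tau\mathbb Z$ and $E=\mathbb C/L$. Fix points $z_1,\dots,z_N\in\mathbb C$, distinct modulo $L$, with $N\ge1$. Fix dominant weights $\lambda_i$, and set
$$V=\bigotimes V_{\lambda_i},\qquad \mathbb V=\bigotimes\mathbb V_{\lambda_i},\qquad Z=\bigotimes Z_{\lambda_i},\qquad m=\dim V[0].$$
We assume $m>0$, since otherwise there is no eigenvalue problem. Then $\sum\lambda_i$ lies in the root lattice, and $G$ acts on $V$.

Let $Y$ be the space of opers (1), in the coordinate $z$, whose coefficients are elliptic functions, regular outside the $z_i$, with regular singularity and residue $-\lambda_i-\rho$ at $z_i$. It is an affine space, and by Riemann–Roch
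$$\dim Y=N\sum_j(d_j-1)=N\dim\check{\mathfrak n}.\tag{4}$$
Let $\mathrm{Op}\subset Y$ be the subscheme $\nu_1=\dots=\nu_N=0$, and put $\mathcal A=\mathbb C[\mathrm{Op}]$. By Serre duality, $\mathcal A$ is the quotient of $Z$ by the elements
$$\sum_i\operatorname{res}_{t=0}f(z_i+t)\,v^{(i)}_j(t)\,dt,\qquad f\in\mathbb C[E\setminus\{z_i\}].\tag{5}$$
The grading of $Z$ induces a filtration of $\mathcal A$. We put $I_j=v^{(1)}_{j,d_j}$ and $R=\mathbb C[I_1,\dots,I_r]$.

## 2. The Gaudin–Calogero system for a simple Lie algebra.

*2.1. Conformal blocks.* We follow [10] and [17], except that the parameter of the bundle varies in $\mathfrak g$ rather than in $\mathfrak h$. This will control the singularities along the root hyperplanes.

Let $\mathfrak g^\circ$ be the set of $x\in\mathfrak g$ such that $\operatorname{ad}x$ has no eigenvalue in $L\setminus\{0\}$, and let $U\subset\mathfrak g^\circ$ be open. Consider pairs $(\xi,X)$, where $\xi$ is a holomorphic vector field on $U$ and $X(x,z)$ is a $\mathfrak g$-valued function, holomorphic except for poles of bounded order at $z\in\{z_i\}+L$, such that
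$$X(z+1)=X(z),\qquad X(z+\tau)=e^{2\pi\mathrm i\operatorname{ad}x}X(z)-\frac{e^{2\pi\mathrm i\operatorname{ad}x}-1}{\operatorname{ad}x}\,\xi.\tag{6}$$
These conditions say that $\partial_\xi+X$ preserves the sections of the bundle with multipliers $1$ and $e^{2\pi\mathrm ix}$. So the pairs form a Lie algebra $\mathcal L$.

Let $\theta$ be the odd theta function of $L$, with $\theta'(0)=1$. Set
$$\kappa_1(z,s)=\frac1s-\frac{\theta(z-s)}{\theta(z)\theta(s)},\qquad \kappa_n=\frac{(-\partial_z)^{n-1}\kappa_1}{(n-1)!}=z^{-n}+O(1).$$
These functions are regular at $s=0$. As $a$ runs over a basis of $\mathfrak g$, the pairs
$$([x,a],\,a),\qquad \big(\delta_{n1}a,\ \kappa_n(z-z_i,\operatorname{ad}x)a\big)\tag{7}$$
form a basis of $\mathcal L$ over $\mathcal O(U)$. Indeed, subtracting pairs of the second kind removes the poles of $X$. Its Fourier coefficients of index $n\neq0$ are then killed by the invertible operators $e^{2\pi\mathrm in\tau}-e^{2\pi\mathrm i\operatorname{ad}x}$. So $X$ is independent of $z$, and it determines $\xi$.

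Let $(\xi,X)$ act on $\mathcal O(U)\otimes\mathbb V$ by $\partial_\xi+\sum_iX(z_i+t)^{(i)}$. This is a representation of $\mathcal L$. Indeed, under $z\mapsto z+\tau$ the function $(\partial_zX_1,X_2)$ changes by the derivative of a 1-periodic function, so the sum of its residues is zero.

A *block* is a holomorphic function $\Psi:U\to\mathbb V^*$ with $\Psi(Xv)=\partial_\xi\Psi(v)$ for all $(\xi,X)\in\mathcal L$ and $v\in\mathbb V$. A *covariant* is a holomorphic function $\psi:U\to V^*$ which is equivariant under $\mathfrak g$.

**Proposition 2.1.** *Restriction to $V$ is a bijection $\Psi\mapsto\psi$ from blocks to covariants. If $v\in\mathbb V$ has depth $d$, then $\Psi(v)=D_v\psi$, where $D_v$ is a holomorphic differential operator of order at most $d$ on $\mathfrak g^\circ$, depending linearly and $G$-equivariantly on $v$. Its part of order $d$ is obtained from $v$ by the substitution $a[-n]^{(i)}\mapsto\delta_{n1}\partial_a$.*

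**Proof.** A pair of the second kind in (7) acts as $a[-n]^{(i)}$ plus terms which do not raise the depth. So the ordered monomials in these pairs, applied to a basis of $V$, form a basis of $\mathcal O(U)\otimes\mathbb V$. This module is therefore induced, in the sense of Lie algebroids, from the module $\mathcal O(U)\otimes V$ over the pairs of the first kind. The bijection is Frobenius reciprocity.

The same remark gives $\Psi(a[-n]^{(i)}v)=\delta_{n1}\partial_a\Psi(v)+\Psi(v')$, where $v'$ is holomorphic on $\mathfrak g^\circ$ and has depth at most that of $v$. This defines $D_v$ by induction. To make it equivariant, choose $G$-invariant sections of the surjections $\bigoplus_{i,n}\mathfrak g[-n]^{(i)}\otimes\mathbb V^{d-n}\to\mathbb V^d$, where $\mathbb V^d$ is the part of depth $d$. ∎

*2.2. The operators.* Put $\mathfrak h^\circ=\mathfrak h\cap\mathfrak g^\circ$, and let $\mathfrak h'$ be the set of $u\in\mathfrak h$ with $\alpha(u)\notin L$ for all roots $\alpha$. Let
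$$\delta(u)=\prod_{\alpha>0}\alpha(u),\qquad \Pi(u)=\prod_{\alpha>0}\theta(\alpha(u)).$$
The function $\Pi/\delta$ extends to an invariant function $J$ on $\mathfrak g$, with no zeros on $\mathfrak g^\circ$.

If $\Psi$ is a block and $b\in Z$, then $\Psi\circ b$ is a block. So $Z$ acts on covariants, and we conjugate this action by $J$. By Prop. 2.1, an element $b$ of degree $d$ then acts by a $G$-invariant holomorphic differential operator on $\mathfrak g^\circ$,
$$D(b)=b(\partial)^*+(\text{terms of order}<d).\tag{8}$$
Near a point of $\mathfrak h'$, covariants are the same as $V[0]^*$-valued functions on $\mathfrak h'$. Thus $D(b)$ has a radial part, and we set
$$H(b)=\delta\circ\operatorname{rad}D(b)\circ\delta^{-1}.$$
The operators coming from $S_1$ are the Gaudin–Calogero Hamiltonians, computed in this way in [17]. The others are their higher analogues.

**Proposition 2.2.** *The homomorphism $H$ factors through $\mathcal A$. For $b$ of degree $d$,*
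$$H(b)=b(\partial)^*+\sum\frac{c(u)}{\alpha_1(u)\cdots\alpha_l(u)}\,q(\partial),\qquad \deg q<d,\quad l+\deg q\le d,\tag{9}$$
*where the $\alpha_s$ are roots and the matrices $c$ are holomorphic on $\mathfrak h^\circ$. The $H(b)$ commute with $W$, and with the translations*
$$\varphi(u)\mapsto\varphi(u+\gamma),\qquad \varphi(u)\mapsto\varphi(u+\tau\gamma)\circ e^{2\pi\mathrm i\sum z_i\gamma^{(i)}}\qquad(\gamma\in\Lambda).\tag{10}$$

**Proof.** Differentiate the equivariance condition $n-1$ times. At $u\in\mathfrak h$, this expresses $\alpha(u)\,\partial_{e_\alpha}\partial_{a_1}\cdots\partial_{a_{n-1}}\psi$ as a constant combination of derivatives of order $n-1$. Together with (8), this gives (9). The $W$-invariance follows from the $G$-invariance of $D(b)$.

The proof of Prop. 2.1 also applies over $\mathfrak h'$, to the pairs with $\xi\in\mathfrak h$. The resulting blocks correspond to $V[0]^*$-valued functions, and they are the restrictions of the previous ones. Condition (6) is unchanged by $u\mapsto u+\gamma$, and $\Pi$ changes at most by a sign. This gives the first invariance in (10).

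For the second, note that $X\mapsto X^\gamma=\operatorname{Ad}(e^{2\pi\mathrm iz\gamma})X$ takes solutions of (6) at $u$ to solutions at $u+\tau\gamma$. Let $\Gamma=\exp\big(2\pi\mathrm i\sum_i(z_i\gamma[0]+\gamma[1])^{(i)}\big)$; it commutes with $Z$. Since $\sum_i\operatorname{res}_{z_i}(\gamma,X)=(\gamma,\xi)$, we have
$$\Gamma X\Gamma^{-1}=X^\gamma-2\pi\mathrm ih^\vee(\gamma,\xi).$$
So $e^{-2\pi\mathrm ih^\vee(\gamma,u)}\Psi(u+\tau\gamma)\circ\Gamma$ is a block whenever $\Psi$ is one. The exponential is a constant multiple of $\Pi(u+\tau\gamma)/\Pi(u)$, which proves the invariance.

It remains to show that the elements (5) act by zero; we recall the standard argument. Fix $u\in\mathfrak h'$ and a block $\Psi$. For $\eta$ in the root lattice, let $K_\eta$ be the space of meromorphic functions of $z$ with poles in $\{z_i\}+L$ and multipliers $1$, $e^{2\pi\mathrm i\eta(u)}$. For $S\in\mathbb V_0$ of weight $\eta$ and $f\in K_\eta$, put $S_f=\sum_i\operatorname{res}f(z_i+t)S(t)^{(i)}dt$. We prove that $\Psi(u)\circ S_f=0$ by induction on the depth of $S$.

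In depth 0 this is the residue theorem, and in depth 1 it is the definition of a block. Let $S=a[-n]S'$, with $a$ and $S'$ of weights $\eta_1$ and $\eta_2$. Since $(E\setminus\{z_i\})^2$ is affine, there is a function $F(z,w)$ with the multipliers of $K_{\eta_1}$ in $z$ and of $K_{\eta_2}$ in $w$, with poles only at the marked points and on the diagonal, and with leading term $f(w)(z-w)^{-n}$. The Jacobi identity for fields gives
$$\sum_{i,l}\operatorname*{res}_{z=z_i}\operatorname*{res}_{w=z_l}F\,a(z)S'(w)-\sum_{i,l}\operatorname*{res}_{w=z_l}\operatorname*{res}_{z=z_i}F\,S'(w)a(z)=S_f+\sum_{n'<n}(a[-n']S')_{f_{n'}},$$
with $f_{n'}\in K_\eta$. Applied to a vector, the left side is a finite sum of vectors in the images of operators $a_g$ ($g\in K_{\eta_1}$) and $S'_g$ ($g\in K_{\eta_2}$). By induction, $\Psi(u)$ kills these and the last sum. So it kills the image of $S_f$. Now take $S=S_j$. ∎

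*2.3. The algebra of operators.* We pass to leading terms, as is done in genus zero in [8].

**Proposition 2.3.** *The homomorphism $H$ is injective on $\mathcal A$. The algebras $\operatorname{gr}\mathcal A$ and $\mathcal A$ are reduced, and free of rank $m$ over $R$. In particular $\mathrm{Op}$ is Cohen–Macaulay, of pure dimension $r$.*

**Proof.** In (5), take for $f$ a function with one pole of order at least 2, a function with two simple poles, or the constant 1. The leading terms are, respectively,
$$v^{(i)}_{j,n}\quad(n>d_j),\qquad v^{(i)}_{j,d_j}-v^{(1)}_{j,d_j},\qquad\sum_iv^{(i)}_{j,d_j-1}.$$
Let $\bar{\mathcal A}$ be the quotient of $Z$ by these elements. It surjects onto $\operatorname{gr}\mathcal A$. By (3), (B) and (C),
$$\bar{\mathcal A}/(I_1,\dots,I_r)\simeq V/\mathfrak g^eV,$$
and this space has dimension $m$. Hence $\bar{\mathcal A}$ is generated over $R$ by $m$ homogeneous elements.

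By Prop. 2.2, taking symbols gives homomorphisms
$$\bar{\mathcal A}\to\operatorname{gr}\mathcal A\to\mathbb C[\mathfrak h]\otimes\operatorname{End}V[0],\qquad b\mapsto b(\mu).$$
For generic $\mu\in\mathfrak h$, (B) says that $Z$ acts on $V$ by all the operators which are diagonal in some basis. This basis consists of weight vectors, so the image of $Z$ in $\operatorname{End}V[0]$ is a diagonal algebra of dimension $m$. The symbols of the $m$ generators are therefore linearly independent over $\mathbb C[\mathfrak h]$.

It follows that $\bar{\mathcal A}$ is free of rank $m$, that the composite map is injective, and that $\bar{\mathcal A}=\operatorname{gr}\mathcal A$. The symbols are generically diagonalizable, so this algebra is reduced. All these properties pass to $\mathcal A$. ∎

## 3. Opers and commuting schemes.

*3.1. The monodromy map.* Let $\mathfrak C\subset\check G\times\check G$ be the subscheme $ABA^{-1}B^{-1}=1$. It is irreducible, of dimension $\dim\check G+r$ ([21]). At a point of $\mathfrak C$, the image of the differential of the commutator is the orthogonal complement of the joint centralizer $\check{\mathfrak g}^{A,B}$. So $\mathfrak C$ is smooth wherever $\dim\check{\mathfrak g}^{A,B}=r$.

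A point $y\in Y$ is a connection on the trivial $\check G$-bundle over $E\setminus\{z_i\}$. Since $\nu$ is nilpotent, (2) has a fundamental solution $h(t)t^{-\nu}$, with $h(0)=1$ and $h$ holomorphic in $t$ and $y$. The gauge transformations $t^{-\lambda_i}$ contribute central factors to the local monodromies. Their product is 1, because $\sum\lambda_i$ is in the root lattice. So the monodromies $A(y)$, $B(y)$ along the periods $1$, $\tau$ satisfy
$$ABA^{-1}B^{-1}=\prod_{i=1}^N g_i(y)\,e^{-2\pi\mathrm i\nu_i(y)}\,g_i(y)^{-1},\tag{11}$$
where the connection matrices $g_i(y)$ are holomorphic in $y$. In particular, $(A,B)$ maps $\mathrm{Op}$ to $\mathfrak C$.

**Lemma 3.1.** *Let $\chi\in\mathrm{Op}$. If $X\in\check{\mathfrak g}$ is fixed by $A(\chi)$ and $B(\chi)$, and lies in $\operatorname{Ad}g_i(\chi)\,\check{\mathfrak b}$ for every $i$, then $X=0$.*

**Proof.** The vector $X$ extends to a single-valued flat section $X(z)$ of the adjoint bundle. In the gauge (2) at $z_i$, this section is holomorphic, and its value at $t=0$ lies in $\check{\mathfrak b}$. Consider the Lie subalgebra
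$$\mathfrak k=\check{\mathfrak b}[[t]]\oplus\bigoplus_{\check\alpha>0}t^{\langle\lambda_i+\rho,\check\alpha\rangle}\check{\mathfrak g}_{-\check\alpha}[[t]].$$
The flatness equation has the form $t\partial_tX=-[Q,X]$, with $Q\in\mathfrak k\cap t\check{\mathfrak g}[[t]]$. By induction on the Taylor coefficients, $X\in\mathfrak k$.

Return to the gauge (1). Suppose that $X\ne0$, and let $X_l$ be its nonzero component of lowest principal degree. Unipotent gauge transformations do not change $X_l$. If $l<0$, undoing $t^{-\lambda_i}$ gives $X_l=O(t^{-l})$ at each $z_i$. Then $X_l$ is holomorphic on $E$ and has a zero, so it vanishes. If $l\geq0$, flatness gives $[p_{-1},X_l]=0$, while $\operatorname{ad}p_{-1}$ is injective on $\check{\mathfrak b}$. Both cases are impossible. ∎

**Lemma 3.2.** *The set of $\chi\in\mathrm{Op}$ such that $A(\chi)$ is not regular is a nowhere dense analytic subset.*

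**Proof.** Every irreducible component of $\mathrm{Op}$ surjects onto $\operatorname{Spec}R$. So it is enough to find one fiber on which $A$ is regular.

Choose $\beta_j$ such that $p_{-1}+\sum\beta_jp_j$ is conjugate to a real regular element $\mu\in\check{\mathfrak h}$. Take $\chi$ in the fiber $I_j=\ell^{d_j}\beta_j$, with $\ell\to+\infty$. Since $\operatorname{gr}\mathcal A$ is finite and free over $R$, an element of $\mathcal A$ of degree at most $n$ is $O(\ell^n)$ on this fiber. Hence $v_j(z)=\ell^{d_j}\beta_j+O(\ell^{d_j-1})$ on a circle $z_0+\mathbb R/\mathbb Z$ avoiding the marked points. After a constant conjugation, the connection on this circle is $\partial_z+\ell\mu+O(1)$.

Let $X=X_0+X_1$ be a periodic flat section of the adjoint bundle, where $X_0\in\check{\mathfrak h}$ and $X_1$ is the sum of the root components. Multiply the equation for each root component by the conjugate of that component, integrate, and take real parts. This gives $\|X_1\|\le C\ell^{-1}\|X\|$ in the $L^2$ norm. The Cartan component of the equation gives $\|X_0'\|\le C\|X_1\|$.

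If $X_0$ has mean zero and $\ell$ is large, these inequalities force $X=0$. So the fixed space of $\operatorname{Ad}A$ has dimension at most $r$. ∎

*3.2. The local structure of the spectrum.* The *type* of a Cohen–Macaulay local ring is the dimension of the socle of its quotient by a system of parameters. It is unchanged by completion, by adjoining variables, and by dividing by a regular sequence ([2]).

**Theorem 3.3.** *Let $\chi\in\mathrm{Op}$ have monodromy $(A,B)$. Then $\mathfrak C$ is Cohen–Macaulay at $(A,B)$, and the germ of $\mathrm{Op}$ at $\chi$ is cut out of $Y\times\mathfrak C$ by a regular sequence. In particular, the type of $\mathrm{Op}$ at $\chi$ equals the type of $\mathfrak C$ at $(A,B)$.*

**Proof.** We work with analytic germs. Let $\mathcal X\subset Y\times\check G^2\times\check{\mathfrak n}^N$ be the germ at $(\chi,A,B,0)$ of the space of $(y,A',B',\nu')$ such that
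$$A'B'A'^{-1}B'^{-1}=\prod_i g_i(y)\,e^{-2\pi\mathrm i\nu'_i}\,g_i(y)^{-1}.$$
Consider the differential of this equation with respect to $(A',B',\nu')$. A vector orthogonal to its image satisfies the hypotheses of Lemma 3.1, so the differential is onto. Thus $\mathcal X\to Y$ is smooth. By (4), its relative dimension is $c=\dim\check G+\dim Y$.

By (11), the map $y\mapsto(y,A(y),B(y),\nu(y))$ is a section of $\mathcal X\to Y$. Its image is therefore defined by $c$ equations $F=(F_1,\dots,F_c)$. The subspace $\nu'=0$ of $\mathcal X$ is $Y\times\mathfrak C$, and its intersection with the section is $\mathrm{Op}$, in both cases as analytic spaces with their structure sheaves. So, if $O$ denotes the local ring of $Y\times\mathfrak C$,
$$O/(F)=\mathcal O_{\mathrm{Op},\chi},\qquad\dim O=c+r.$$
Let $I=(I_j-I_j(\chi))_j$. Then $(F,I)$ is a system of parameters of $O$.

At points of $\mathrm{Op}$ where $\mathfrak C$ is smooth, $F$ is a regular sequence, since its zero set has codimension $c$. By Lemma 3.2, the Koszul homology modules $H_s(F;O)$ with $s>0$ therefore have dimension less than $r$. Their Koszul Euler characteristics with respect to $I$ vanish ([2, §4.7]). Writing $\operatorname{Eu}$ for the Koszul Euler characteristic, we get
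$$\operatorname{Eu}(F,I;O)=\sum_s(-1)^s\operatorname{Eu}\big(I;H_s(F;O)\big)=\operatorname{Eu}\big(I;O/(F)\big)=\operatorname{length}O/(F,I).$$
The last equality holds because $O/(F)$ is Cohen–Macaulay (Prop. 2.3).

By Serre's theorem, the left side is the multiplicity of the parameter ideal $(F,I)$. A local ring in which some parameter ideal has multiplicity equal to its colength is Cohen–Macaulay ([2, §4.7]). So $O$ is Cohen–Macaulay, and $F$ is a regular sequence. ∎

*3.3. An oper with central monodromy.* Pull back the oper $\partial_w+p_{-1}$ of $\mathbb CP^1$ by the double covering $w=\wp(z)$. At each of the four ramification points, choose a projective coordinate $w$ vanishing at the image. The pull-back is $\partial_t+w'(t)p_{-1}$, where $w'$ has a simple zero. A holomorphic Cartan gauge transformation brings it to the form (2), with $\lambda=\rho$ and $\nu=0$.

We obtain a point $\chi_\wp\in\mathrm{Op}$ for the data
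$$N=4,\qquad\{z_i\}=\tfrac12L/L,\qquad\lambda_i=\rho.\tag{12}$$
Its monodromies $A$ and $B$ are central in $\check G$.

**Corollary 3.4.** *For any complex reductive Lie algebra, the scheme defined by $[x,y]=0$ is Cohen–Macaulay, reduced and normal.*

**Proof.** It suffices to treat a simple Lie algebra, which we write as $\check{\mathfrak g}$. By Thm. 3.3 applied to $\chi_\wp$, the scheme $\mathfrak C$ is Cohen–Macaulay at a central pair, hence at $(1,1)$.

Over a local Artinian $\mathbb C$-algebra, for $x,y$ with coefficients in the maximal ideal, $e^x$ and $e^y$ commute if and only if $[x,y]=0$. So the completion of $\mathfrak C$ at $(1,1)$ is that of the scheme $[x,y]=0$ at the origin. This scheme is a cone, so it is Cohen–Macaulay everywhere.

It is irreducible of dimension $\dim\check{\mathfrak g}+r$ ([21]), and smooth where $x$ is regular. Hence it is reduced. Its singular locus has codimension at least 2 ([20]), so it is normal. ∎

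## 4. Eigenfunctions near the root hyperplanes.

*4.1. The holonomic system.* For $\beta\in\mathbb C^r$, let $\mathcal E_\beta$ be the sheaf on $\mathfrak h'$ of $V[0]^*$-valued solutions of
$$H(I_j)\varphi=\beta_j\varphi,\qquad j=1,\dots,r.\tag{13}$$
Let $\mathcal D$ be the sheaf of differential operators on $\mathfrak h'$. Let $\mathcal M=\mathcal D\otimes V[0]$ be the module of operators from $V[0]^*$-valued functions to scalar functions. The algebra $\mathcal A$ acts on it by composition on the right.

Choose a homogeneous basis $(q_l)$ of $S\mathfrak h$ over $(S\mathfrak h)^W$. The symbol of $H(I_j)$ is $P_j$, so $\mathcal M$ is free over $\mathcal O\otimes R$, with basis formed by the $q_l(\partial)$ tensored with a basis of $V[0]$. Its quotient $\mathcal M_\beta$ by the $I_j-\beta_j$ is thus a flat bundle of rank $m|W|$, and (13) is equivalent to
$$\partial_a\,q_l(\partial)\varphi=\sum_{l'}\Theta_{a,l,l'}(u,\beta)\,q_{l'}(\partial)\varphi,\qquad a\in\mathfrak h.\tag{14}$$

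Give weight $d_j$ to $\beta_j$, weight 1 to each $1/\alpha(u)$, and weight 0 to holomorphic functions on $\mathfrak h^\circ$. Induction on the order, using (9), shows that $\Theta_{a,l,l'}$ is a sum of terms of weight at most $1+\deg q_l-\deg q_{l'}$. The terms which reach this weight through $\beta$ alone are those of the system $P_j(\partial)\varphi=\beta_j\varphi$.

*4.2. Duality.* The transposed operators $D(b)^t$ act on $V$-valued functions on $\mathfrak g^\circ$. They are invariant and of the form (8), with leading part $b(-\partial)$. Weyl's integration formula on the compact form of $\mathfrak g$ gives
$$H(b)^t=\delta\circ\operatorname{rad}\big(D(b)^t\big)\circ\delta^{-1}.$$
So 4.1 applies to the transposed system. We denote the corresponding objects by $\mathcal E^t_\beta$ and $\mathcal M^t_\beta$.

**Lemma 4.1.** *There is a perfect pairing of local systems $\mathcal E_\beta\otimes\mathcal E^t_\beta\to\mathbb C$ such that*
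$$\langle H(b)\varphi,\phi\rangle=\langle\varphi,H(b)^t\phi\rangle,\qquad\langle w\varphi,w\phi\rangle=\det(w)\langle\varphi,\phi\rangle\quad(w\in W).$$

**Proof.** The Koszul complex of the $I_j-\beta_j$ on $\mathcal M$ is a free resolution of $\mathcal M_\beta$. Apply $\mathcal Hom_{\mathcal D}(\cdot,\mathcal D)$, and pass from right to left modules using the volume form $du$. This replaces each operator by its transpose, and identifies $\mathcal Ext^r_{\mathcal D}(\mathcal M_\beta,\mathcal D)$ with $\mathcal M^t_\beta$.

For a flat bundle, this Ext sheaf is canonically the dual bundle tensored with the top forms ([15, §2.6]). These identifications commute with $\mathcal A$ and $W$, except that $w$ multiplies $du$ by $\det w$. ∎

*4.3. Absence of monodromy.* We call a solution *regular* if it equals $\delta\psi|_{\mathfrak h}$, where $\psi$ is a covariant holomorphic near $0\in\mathfrak g$.

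**Proposition 4.2.** *Every local solution of (13) extends meromorphically to $\mathfrak h$. It is regular if and only if it is anti-invariant under $W$. The same statements hold for the transposed system on $\mathfrak h^\circ$.*

**Proof.** Let $u_0\in\mathfrak h^\circ$ lie on exactly one root hyperplane, $\alpha=0$. Use the coordinates $s=\alpha(u)$ and $u'\in\alpha^\perp$. By the weight bound in 4.1, the functions $s^{\deg q_l}q_l(\partial)\varphi$ satisfy a system with at most a simple pole at $s=0$. So the solutions have moderate growth. (This rescaling is the one used in [3].)

Let $T$ be the operator on local solutions given by continuation from $s$ to $e^{\pi\mathrm i}s$, followed by the reflection in $\alpha$. Then $T^2$ is the monodromy. Decompose $V[0]^*$ according to the spin $n=0,1,\dots$ of the subalgebra $sl_2$ attached to $\alpha$. The reflection acts on spin $n$ by $(-1)^n$.

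The leading part of $D(I_1)$ is a multiple of the Laplacian. So, up to a constant factor, its radial part is
$$\partial_s^2+\frac2s\partial_s-\frac{n(n+1)}{s^2}+c\,\partial_s+\frac{c'}s+D'.\tag{15}$$
Here $c,c'$ are holomorphic matrices, and $D'$ has holomorphic coefficients and involves only $\partial_{u'}$. The possible leading exponents of $\psi=\varphi/\delta$ are thus the integers $n$ and $-n-1$. Hence $T^2$ is unipotent.

Suppose that $\varphi$ lies in the generalized eigenspace of $T$ for $-1$. Write the spin $n$ component of $\psi$ as $s^nF_n$, and put $\zeta=s^2$. Continuing $F=(F_n)$ around $\zeta=0$ amounts to applying $-T$. Therefore
$$F=\sum_{k\ge k_0}\zeta^kF^{(k)}(u',\log\zeta),$$
with $F^{(k)}$ polynomial in $\log\zeta$.

By the theory of spherical harmonics, $\psi$ is the restriction of a covariant holomorphic near $u_0$ if and only if $F$ is holomorphic in $(\zeta,u')$. The operator $D(I_1)$ preserves such covariants. So, as an operator on $F$, (15) has holomorphic coefficients, and it takes the form
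$$4\zeta\partial_\zeta^2+\Xi(\zeta,u')\partial_\zeta+D'',$$
where $D''$ involves only $\partial_{u'}$. The first three terms of (15) contribute $4n+6$ to the diagonal of $\Xi$. The term $c\,\partial_s$ contributes $2s^{1+n'-n}c_{nn'}$ to the block $(n,n')$, and this vanishes at $s=0$ when $n\le n'$. So $\Xi(0,u')$ is triangular, with diagonal entries $4n+6$.

Assume $F^{(k_0)}\neq0$, and put $\vartheta=k_0+\partial/\partial\log\zeta$. The lowest term of the equation is
$$\big(4\vartheta-4+\Xi(0,u')\big)\,\vartheta F^{(k_0)}=0.$$
The first factor is invertible on polynomials in $\log\zeta$, since $4k_0+4n+2\ne0$. Hence $k_0=0$, and $F^{(0)}$ contains no logarithm. The solution $(T+1)\varphi$ is of the same kind and has no terms with $k\leq0$, so it vanishes. Thus $T\varphi=-\varphi$, and $F$ is holomorphic.

This argument applies also to the transposed system. By Lemma 4.1, the generalized eigenspace of $T$ for $+1$ in $\mathcal E_\beta$ is dual to the one for $-1$ in $\mathcal E^t_\beta$. So $T=1$ on it. We conclude that $T^2=1$ for both systems.

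Since $\alpha(\Lambda)=\mathbb Z$, each hyperplane of $\mathfrak h\setminus\mathfrak h'$ is obtained from a root hyperplane by the translations (10). So $\mathcal E_\beta$ has trivial monodromy, and so does its dual. The solutions have poles of finite order at generic points of the hyperplanes. By Hartogs' theorem they are meromorphic.

A regular solution is clearly anti-invariant. Conversely, if $\varphi$ is anti-invariant, then $\varphi/\delta$ extends to a $G$-equivariant function on the regular semisimple part of $\mathfrak g^\circ$. We have shown that it is holomorphic near each $u_0$, hence near each element whose semisimple part is conjugate to some $u_0$. The remaining set has codimension at least 2, and Hartogs' theorem applies again. ∎

## 5. Multiplicities.

From now on, $\mathcal E_\beta$ denotes the space of global meromorphic solutions. It carries commuting actions of $W$ and of $\mathcal A_\beta=\mathcal A/(I_j-\beta_j)$. For $\chi\in\mathrm{Op}$ lying over $\beta$, let $\mathcal E_\chi\subset\mathcal E_\beta$ be the joint eigenspace of $H(\mathcal A)$ with eigenvalue $\chi$. Superscripts $+$ and $-$ denote invariants and anti-invariants of $W$.

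**Proposition 5.1.** *For every $\beta$, the $W$-module $\mathcal E_\beta$ is the sum of $m$ copies of the regular representation. There are isomorphisms of $\mathcal A$-modules*
$$\mathcal E_\beta^-\simeq\mathcal A_\beta,\qquad\mathcal E_\beta^+\simeq\mathcal A_\beta^*.\tag{16}$$

**Proof.** *The action of $W$.* First take $\beta_j=P_j(\ell\mu)$, where $\mu\in\mathfrak h_{\mathbb R}=\Lambda\otimes\mathbb R$ is regular and $\ell$ is large. Choose $u_1$ such that $u_1+\mathfrak h_{\mathbb R}\subset\mathfrak h'$. On this real affine space, the vector $\Phi=(\ell^{-\deg q_l}q_l(\partial)\varphi)_l$ satisfies the $\Lambda$-periodic system
$$\partial_a\Phi=(\ell\,C_a+O(1))\Phi,$$
by 4.1. The constant matrices $C_a$ are simultaneously diagonalizable, with eigenvalues $(w\mu,a)$, $w\in W$.

Let $\varphi$ be a joint eigenvector of the translations by $\Lambda$. Then $\Phi=e^{(\eta,u)}\Phi_0$, with $\Phi_0$ periodic. Among the components of $\Phi_0$ in the joint eigenspaces of the $C_a$, take one of largest $L^2$ norm on the torus. Pair the equation with this component and take real parts. We find $\operatorname{Re}\eta=\ell w\mu+O(1)$ for some $w$. So $\operatorname{Re}\eta$ is regular for large $\ell$.

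Group the generalized eigenspaces of $\Lambda$ according to the Weyl chamber containing $\operatorname{Re}\eta$. This decomposes $\mathcal E_\beta$ into $\mathcal A$-submodules which $W$ permutes simply transitively. Hence, for these $\beta$,
$$\mathcal E_\beta\simeq\mathbb C[W]\otimes\mathcal E_\beta^+\quad\text{as a module over $W$ and $\mathcal A$.}\tag{17}$$
The $W$-module $\mathcal E_\beta$ depends continuously on $\beta$, so the first assertion holds for all $\beta$. By Lemma 4.1, it also holds for $\mathcal E^t_\beta$.

*Formal covariants.* Let $C=(\mathbb C[\mathfrak g]\otimes V)^G$. Its dual $C^*$ is the space of formal $V^*$-valued covariants at $0\in\mathfrak g$. The operators $D(b)$ define an action of $\mathcal A$ on $C$, since a covariant is determined by its restriction to $\mathfrak h$. By (8), an element $b$ of degree $d$ acts as multiplication by $b(\mu)$, plus terms which raise the degree by less than $d$. So, by (C), $C$ is free of rank $m$ over $R$.

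The filtered $\mathcal A$-module $\operatorname{Hom}_R(C,R)$ has associated graded $\operatorname{Hom}_R(\operatorname{gr}C,R)$. By (C), the quotient of the latter by the $I_j$ is $(V^{\mathfrak g^e})^*$, on which $b$ acts by $b(e)^*$. This is a quotient of $V^*$, so it is cyclic by (B). By the graded Nakayama lemma, $\operatorname{Hom}_R(C,R)$ is a cyclic $\mathcal A$-module. Like $\mathcal A$, it is free of rank $m$ over $R$, so it is isomorphic to $\mathcal A$. Therefore
$$C\simeq\omega:=\operatorname{Hom}_R(\mathcal A,R).\tag{18}$$
For the transposed system we use $C^t=(\mathbb C[\mathfrak g]\otimes V^*)^G$. We evaluate at $-e$ and use the cyclicity of $V$. This gives $C^t\simeq\omega$.

*Conclusion.* By Prop. 4.2, Taylor expansion embeds $\mathcal E^-_\beta$ in the space of formal solutions, which is
$$(C\otimes_R\mathbb C_\beta)^*\simeq(\omega\otimes_R\mathbb C_\beta)^*=\mathcal A_\beta.$$
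Both spaces have dimension $m$, so $\mathcal E_\beta^-\simeq\mathcal A_\beta$. In the same way, $(\mathcal E^t_\beta)^-\simeq\mathcal A_\beta$. By Lemma 4.1, $\mathcal E^+_\beta$ is dual to $(\mathcal E^t_\beta)^-$. ∎

**Theorem 5.2.** *The joint eigenvalues of the Gaudin–Calogero operators $H(\mathcal A)$ are exactly the points of $\mathrm{Op}$. Let $\chi$ be any such point, and let $(A,B)$ be its monodromy.*

*(a) There is exactly one $W$-invariant eigenfunction with eigenvalue $\chi$, up to a scalar.*

*(b) The dimension of the space $\mathcal E^-_\chi$ of regular eigenfunctions is the type of $\mathfrak C$ at $(A,B)$. In particular, it is 1 if the joint centralizer of $A$ and $B$ has dimension $r$.*

*(c) The eigenspace $\mathcal E_\chi$ contains the regular representation of $W$. It equals this representation if $\mathrm{Op}$ is smooth at $\chi$.*

**Proof.** A joint eigenvalue is a character of $\mathcal A$, that is, a point of $\mathrm{Op}$. The $\chi$-eigenspace of $\mathcal A_\beta^*$ is the line spanned by evaluation at $\chi$. By (16), this proves (a) and shows that every $\chi$ occurs.

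The $\chi$-eigenspace of $\mathcal A_\beta$ is the socle of its local factor at $\chi$. Its dimension is the type of $\mathrm{Op}$ at $\chi$. So (b) follows from (16) and Thm. 3.3.

The spaces $\mathcal E_\beta^*$ form a holomorphic vector bundle on $\mathbb C^r$, with commuting actions of $\mathcal A$ and $W$. This bundle is the direct image of a maximal Cohen–Macaulay analytic sheaf on $\mathrm{Op}$, whose fiber at $\chi$ is $\mathcal E^*_\chi$. Each isotypic component of the sheaf is again maximal Cohen–Macaulay, hence locally free on the smooth locus.

The $\beta$ for which (17) was proved are Zariski dense. So, by (a), every irreducible component of $\mathrm{Op}$ has a smooth point at which $\mathcal E_\chi\simeq\mathbb C[W]$. This proves (c) at all smooth points. At the other points it follows from the semicontinuity of fiber dimensions. ∎

**Corollary 5.3.** *For $\mathfrak g=sl_2$, the eigenspace $\mathcal E_\chi$ has dimension 3 if $A,B\in\{\pm1\}$, and dimension 2 otherwise. For any simple $\mathfrak g$ and the data (12), we have $\dim\mathcal E_{\chi_\wp}>|W|$.*

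**Proof.** For $sl_2$ we have $\mathcal E_\chi=\mathcal E_\chi^+\oplus\mathcal E_\chi^-$. A commuting pair in $SL_2$ which is not central has a one-dimensional centralizer. At a central pair, the completion of $\mathfrak C$ is defined by the $2\times2$ minors of a generic $2\times3$ matrix. By the Hilbert–Burch resolution it has type 2.

For general $\mathfrak g$, choose a semisimple $x\in\check{\mathfrak g}$ whose centralizer has semisimple rank one. Near $(x,0)$, the commuting scheme of $\check{\mathfrak g}$ is the product of a smooth germ and the germ at the origin of the commuting scheme of $sl_2$. So it is not Gorenstein there. Being a cone, it is not Gorenstein at the origin either. Hence $\dim\mathcal E^-_{\chi_\wp}\geq2$, and we apply Thm. 5.2(c). ∎

## Remarks.

1. The example (12) can be checked by hand for $sl_2$. The points of $Y$ are the operators
$$\partial_z^2-3\wp(2z)-\sum_ic_i\,\zeta(z-z_i)-\mathrm{const},\qquad\sum_i c_i=0,$$
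where $\zeta$ is now the Weierstrass function. The constant term of the potential is the same at the four half-periods, and the condition $\nu_i=0$ says that it equals $c_i^2$. So $\mathrm{Op}$ is given by $\sum c_i=0$ and $c_1^2=c_2^2=c_3^2=c_4^2$. This is the union of three non-coplanar lines meeting at $\chi_\wp$, and its type at that point is indeed 2.

2. For $r\geq2$, we have not determined the multiplicities of the other representations of $W$ at singular points of $\mathrm{Op}$. Thm. 5.2 suggests that $\mathcal E_\chi^*$ is the fiber at $(A,B)$ of the direct image of the structure sheaf of the normalized isospectral commuting variety, in the group version of [13]. We do not prove this.
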